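\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\En}{\mathcal E}
\newcommand{\Tu}{\mathcal T}
\newcommand{\Hs}{\mathbf H}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\title{Desingularizing minimal hypersurfaces that cross a mirror}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lawson surfaces and the Costa--Hoffman--Meeks surfaces of large
genus approximate two minimal surfaces crossing at a right angle. We
construct their analogues in ambient dimensions four to seven. More
generally, we desingularize every nondegenerate crossing in a closed
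manifold of these dimensions in which one hypersurface is a mirror of
the configuration. The proof is a local mini-max argument for the
Allen--Cahn energy.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected Riemannian manifold of dimension $n+1$, and let
$P$ and $\Sigma$ be two-sided embedded minimal hypersurfaces which meet
transversally along $\Gamma\neq\emptyset$. The desingularization
problem asks whether the varifold
\[
  V_0:=|P|+|\Sigma|
\]
is a limit of smooth embedded minimal hypersurfaces.

For $n=2$ this problem has a long history. The Lawson surfaces
$\xi_{g,1}$ \cite{La} converge to two orthogonal great spheres, and the
Costa--Hoffman--Meeks surfaces \cite{Co,HM} converge to a catenoid
together with its waist plane \cite{HM2}. Kapouleas \cite{Ka,Ka2}
developed a gluing method in which the curve $\Gamma$ is replaced by a
bent Scherk tower. Equivariant min-max theory \cite{Ke} gives another
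approach. For $n\ge3$ the handles must be spread over a curved manifold
$\Gamma$ of dimension at least two, which in general carries no
periodic pattern. To our knowledge the problem has remained open in
these dimensions, even for the two classical configurations, except
where a product structure or a continuous group reduces the dimension.

We work under the following assumptions.
\begin{enumerate}
\item[(H1)] An isometric involution $\tau\ne\mathrm{id}$ fixes $P$
pointwise and preserves $\Sigma$. In particular the crossing is
orthogonal.
\item[(H2)] A finite group $G$ of isometries commutes with $\tau$ and
preserves $P$ and $\Sigma$. An element of $G$ that fixes a point of
$\Gamma$ acts as $\pm\mathrm{id}$ on the normal plane of $\Gamma$
there. Neither $P$ nor $\Sigma$ has a nonzero $G$-invariant normal
Jacobi vector field.
\end{enumerate}
The group $G$ may be trivial; its role is to remove Jacobi fields.
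Nothing is assumed about the Morse indices or the geometry of $\Gamma$.

\begin{theorem}\label{main}
Let $3\le n\le6$.
\begin{enumerate}
\item[(i)] If $M$, $P$, $\Sigma$ are closed and \textup{(H1)},
\textup{(H2)} hold, then there are smooth closed embedded minimal
hypersurfaces $S_j$ with $|S_j|\to V_0$ and
$\area(S_j)<\area(P)+\area(\Sigma)$. They are connected if
$P\cup\Sigma$ is.
\item[(ii)] This applies to two orthogonal equators of the round sphere
$\mathbb S^{n+1}$, and to a minimal Clifford hypersurface together with
a coordinate equator.
\item[(iii)] Let $\Sigma\subset\R^{n+1}$ be the catenoid and $P$ its
waist hyperplane. There are complete, connected, properly embedded
minimal hypersurfaces $S_j\subset\R^{n+1}$ with $|S_j|\to V_0$. Each has
finite total curvature, exactly three ends and a finite symmetry group.
\end{enumerate}
In all cases the convergence is smooth away from $\Gamma$, and the
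Morse index of $S_j$ tends to infinity.
\end{theorem}

The proof does not determine the topology of $S_j$, and it does not
treat crossings without a mirror.

Yau \cite[Problem 32]{Ya} asked for ways to construct complete minimal
hypersurfaces in Euclidean spaces and spheres with finite topology and
no continuous symmetry. In higher dimensions the available methods
include reduction by a continuous group \cite{Hs,Wa} and gluing of
catenoidal pieces \cite{FP,KP,Cou,KZ,AM}. Periodic hypersurfaces of
Scherk type were found in \cite{Pa,CH}. The construction below needs no
local model for the region near $\Gamma$.

We describe hypersurfaces by Allen--Cahn phase functions. The energy is
invariant under the involution $u\mapsto-u\circ\tau$, and the crossing
is a fixed point. As in Clark's theorem \cite{Cl}, a Borsuk--Ulam
argument then gives mini-max levels that approach the level of the
fixed point. The corresponding solutions have Morse index bounded
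independently of the interface width, so their limit interfaces are
smooth, by the argument of Guaraco \cite{Gu}. The main task is to keep
these solutions near $V_0$. For a single smooth nondegenerate
submanifold, De Philippis and Pigati \cite{DP} localized the energy by
means of White's mini-max theorem \cite{Wh}. We need in addition that
the singular varifold $V_0$ is a strict local maximum of area among
invariant stationary integral varifolds.

Section \ref{pre} collects known results and fixes the setting. The
local maximum property is proved in Section \ref{rig}. Section
\ref{var} constructs the Allen--Cahn solutions, and Section \ref{lim}
passes to the limit.

\section{Preliminary}\label{pre}

We use freely the monotonicity formula and Allard's compactness and
regularity theorems \cite{Al}. In particular, if integral varifolds
with bounded mean curvature converge to a smooth hypersurface with
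multiplicity one, then locally they are eventually graphs over it,
converging in $C^1$.

Let $W$ be smooth and even, equal to $(1-u^2)^2/4$ on $[-2,2]$, with
$W''$ positive for $|u|\ge2$ and constant for large $|u|$. Put
$c_W=\int_{-1}^1\sqrt{2W}$ and
\[
  \mu_\varepsilon(u)=c_W^{-1}
  \Big(\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon\Big)
  \,d\mathrm{vol}.
\]
A \emph{phase} is a function $v$ of locally bounded variation with
$|v|=1$. Its perimeter measure is $|\partial v|=\frac12|Dv|$.

\begin{proposition}\label{ac}
Suppose that $\varepsilon_j\to0$ and $\mu_{\varepsilon_j}(u_j)\to\mu$
as Radon measures.
\begin{enumerate}
\item[(a)] Along a subsequence, $u_j$ converges in $L^1_{\rm loc}$ to a
phase $v$ with $|\partial v|\le\mu$.
\item[(b)] If the $u_j$ are uniformly bounded and
$-\varepsilon_j\Delta u_j+W'(u_j)/\varepsilon_j=f_j$ with $f_j\to f$ in
$C^1$, then $\mu=\|V\|$ for an integral varifold $V$ whose mean
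curvature is bounded pointwise by $C|f|$.
\item[(c)] Let $3\le n\le6$. If moreover $f_j=0$ and the $u_j$ are
stable in an open set, then the support of $V$ is a smooth embedded
stable minimal hypersurface there. Such a hypersurface of finite area
in a punctured ball extends smoothly across the puncture.
\end{enumerate}
\end{proposition}

See \cite{Mo} for (a), \cite{HT,RT} for (b) and \cite{TW,SS} for (c).
The Riemannian versions are in \cite{Gu,BW}. These results are local,
so they also apply to sections of a flat real line bundle.

\begin{lemma}\label{bu}
Let $B\subset\R^m$ be a closed ball centered at $0$, and let
$(F_1,F_2):B\times\mathbb S^k\to\R^m\times\R^k$ be continuous. Suppose
that $F_1(a,b)$ is even in $b$, that $F_2(a,b)$ is odd in $b$, and that
$F_1(a,b)\cdot a>0$ for $a\in\partial B$. Then $(F_1,F_2)$ has a zero.
\end{lemma}

\begin{proof}
The map is a section of a vector bundle of rank $m+k$ over
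$B\times\R\mathrm P^k$. Its linear homotopy to $(a,b_1,\dots,b_k)$ has
no zero on the boundary. The latter section has exactly one zero, which
is transversal. Count zeros modulo two.
\end{proof}

We treat two settings together. \emph{Case A} is that of
Theorem~\ref{main}(i). \emph{Case B} serves for part (iii) and is
defined as follows.

Write $(x,y)\in\R\times\R^n$ and $P=\{x=0\}$. Since $n\ge3$, the
catenoid $\Sigma$ is asymptotic to two hyperplanes $x=\pm h$. Let $G$
be the group of signed permutations of the coordinates of $y$. Fix a
large $R_0$. Cut three copies of $(\R/h\Z)\times\R^n$ along the disc
$\{x=h/2,\ |y|<R_0\}$ and glue them cyclically. The resulting branched
cover $M$ equals $(\R/3h\Z)\times B_{R_0}$ over $|y|<R_0$, and it has
three flat ends $(\R/h\Z)\times\{|y|>R_0\}$.

A uniform neighborhood of $P\cup\Sigma$ in $\R^{n+1}$ embeds in $M$,
preserving the metric. The isometries $\tau$ and $G$ lift to $M$. We
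smooth the metric invariantly near the branch locus, away from this
neighborhood. The \emph{middle end} contains the end of $P$, and each
\emph{outer end} contains one end of $\Sigma$. In each end,
$P\cup\Sigma$ is a graph $x=f_0(y)$ with $f_0=O(|y|^{2-n})$. The area
of these graphs over $|y|>R$ exceeds that of their projections by
\[
  \kappa(R)=O(R^{2-n}).
\]

Let $M_R$ be $M$ with the parts $|y|>R$ of the ends removed. A radius
$R_1>R_0+2$ will be fixed in Section~\ref{var}. An integral varifold
$V$ is \emph{admissible} if, in each end, its part over $|y|>R_1$ is a
multiplicity one graph $x=f(y)$ with
\[
  |f|\le h/4,\quad|\nabla f|\le1,\quad\nabla f\in L^2,\quad
  f\in L^{2^*},\qquad 2^*=\tfrac{2n}{n-2}.
\]
For such $V$ set
\[
  \A(V)=\lim_{R\to\infty}\big(\|V\|(M_R)-\|V_0\|(M_R)\big).
\]
In Case A we put $M_R=M$ and $\kappa=0$, and all statements about ends
are void.

Let $I_P$ and $I_\Sigma$ be the index forms. They are defined on the
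space $\mathcal D$ of normal fields, which is $H^1$ in Case A and the
completion of $C_c^\infty$ in the Dirichlet norm in Case B. In both
cases they are compact perturbations of the scalar product.

In Case B, (H2) holds for Jacobi fields in $\mathcal D$. This is clear
for $P$. On $\Sigma$ we expand in spherical harmonics. The fields of
degree zero are spanned by vertical translation and dilation. Their
normal components tend to nonzero constants and have opposite parities
in $x$, so no combination decays on both ends. Degree one is excluded
by $y\mapsto-y$. Horizontal translations give a positive solution of
the radial equation of degree one. So that radial operator is
nonnegative, and those of higher degree are positive.

\section{Rigidity of the crossing}\label{rig}

\begin{proposition}\label{gap}
Let $V_j$ be admissible, $G$-invariant, stationary integral varifolds
with $V_j\to V_0$ and $\A(V_j)\ge0$. Then $V_j=V_0$ for large $j$.
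\end{proposition}

The proof is a blow-up argument in the spirit of Simon \cite{Si}. We do
not know that $V_j$ has any point of density two, and the inequality
$\A\ge0$ takes the place of this information. We write $V=V_j$, take
$j$ large, and let $C$ denote constants independent of $j$.

Put $\Sigma_1=P$ and $\Sigma_2=\Sigma$. Near $\Gamma$, let $x_2$ be the
signed distance to $\Sigma$. On $\Sigma$, let $x_1$ be the signed
distance to $\Gamma$ and $z$ the nearest point of $\Gamma$. Extend
$x_1$ and $z$ constantly along the geodesics normal to $\Sigma$. In the
coordinates $(x_1,x_2,z)$ the involution $\tau$ is $x_1\mapsto-x_1$.
Hence $\Sigma_i=\{x_i=0\}$, the field $\partial_i$ is normal to
$\Sigma_i$, and the unit vectors $e_i=\nabla x_i/|\nabla x_i|$ are
orthogonal.

Let $\pi_i$ be the projection that sets $x_i=0$. Extend $(x_i,\pi_i)$
to tubular coordinates along all of $\Sigma_i$, with fibers normal to
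$\Sigma_i$, using Fermi coordinates away from $\Gamma$. Let
$\Tu_\delta=\{|x_1|,|x_2|<\delta\}$. Fix a small $\delta_0$ and a
cutoff $\chi\in C_c^\infty(-\delta_0,\delta_0)$ with $0\le\chi\le1$ and
$\chi=1$ on $[-\delta_0/2,\delta_0/2]$.

For an $n$-plane $S$ with unit normal $\nu$, put
$t_i^2=1-(\nu\cdot e_i)^2$. There are $\delta_j\to0$ such that, outside
$\Tu_{\delta_j}$, the varifold $V$ consists of graphs $x_i=w_i$ over
$\Sigma_i$ with $\|w_i\|_{C^1}\le\delta_j$. Let $V^i$ consist of the
graph over $\Sigma_i':=\Sigma_i\cap M_{R_1+3}$ and of the part of $V$
in $\Tu_{\delta_j}$ where $t_i=\min(t_1,t_2)$, ties being given to
$V^2$. Let $\theta_i$ be the integer multiplicity of the projection of
$V^i$ under $\pi_i$. It equals $1$ outside $\Tu_{\delta_j}$. With
\[
  b=\chi(x_1)\chi(x_2)\big(1-(\nu\cdot e_1)^2-(\nu\cdot e_2)^2\big),
  \qquad 0\le b\le t_i^2,
\]
define
\begin{gather*}
  D=\sum_i\int x_i^2\,dV^i,\qquad E=\sum_i\int t_i^2\,dV^i,\qquad
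  T=\int b\,dV,\\
  U^+=\sum_i\int_{\Sigma_i'}(\theta_i-1)_+,\qquad
  U^-=\sum_i\area\{\theta_i=0\}.
\end{gather*}
Note that $D,E\to0$ as $j\to\infty$.

In an end, $f-f_0$ solves a uniformly elliptic equation in divergence
form without lower order terms. By the maximum principle it tends to
zero uniformly, which justifies the graph description there. The
Caccioppoli and Hardy inequalities give
\begin{equation}\label{end}
  \int_{\Sigma_i\cap\{|y|>R_1+2\}}
  \big(|\nabla w_i|^2+|y|^{-2}w_i^2\big)\le CD.
\end{equation}
So the graphs over $\Sigma_i\setminus\Sigma_i'$ contribute $O(D)$ to
$\A(V)$.

Let $J_i$ be the Jacobian of $\pi_i$ on $S$. Since $\Sigma_i$ is
minimal and the fibers are normal to it,
\[
  \tfrac14t_i^2-Cx_i^2\le1-J_i\le C(t_i^2+x_i^2).
\]
The area formula gives
\begin{equation}\label{area}
  \A(V)=U^+-U^-+\sum_i\int(1-J_i)\,dV^i+O(D),
\end{equation}
and therefore
\begin{equation}\label{low}
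  U^++\tfrac14E\le\A(V)+U^-+CD.
\end{equation}

\begin{lemma}\label{up}
For every $\delta>0$ there is $C_\delta$ such that, for large $j$,
\[
  \A(V)+T\le\delta\,(E+U^++U^-)+C_\delta D.
\]
\end{lemma}

\begin{proof}
Let $X=\chi(x_1)\chi(x_2)(x_1\partial_1+x_2\partial_2)$ and
$\lambda_i=\dv_{\Sigma_i}X$. Near $\Sigma_i$, the flow of $X$ preserves
$\Sigma_i$ and commutes with $\pi_i$. Hence
$\dv_SX-\lambda_i\circ\pi_i$ is the derivative of $-\log J_i$ along the
induced flow of planes. It therefore vanishes to second order on
$\{x_i=t_i=0\}$, and so does $b$. At points of $\Gamma$ we have
$\lambda_i=1$ and $\dv_SX=1+b$ for every $S$. By Taylor's formula,
\[
  |\dv_SX-b-\lambda_i\circ\pi_i|
  \le C\big(x_i^2+|x_i|t_i+\dist(\cdot,\Gamma)\,t_i^2\big).
\]
Since $\int_{\Sigma_i}\lambda_i=0$,
\[
  \int\lambda_i\circ\pi_i\,dV^i
  =\int_{\Sigma_i'}\lambda_i(\theta_i-1)
  +\int(\lambda_i\circ\pi_i)(1-J_i)\,dV^i.
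\]
Here $|\lambda_i-1|\le C\dist(\cdot,\Gamma)$. Thus
$\int\dv_SX\,dV=0$ and \eqref{area} yield
\[
  \A(V)+T\le C\delta_j(U^++U^-)+C\Big(D+\sqrt{DE}
  +\sum_i\int\dist(\cdot,\Gamma)\,t_i^2\,dV^i\Big).
\]
The part of the last sum in $\Tu_\delta$ is at most $C\delta E$. The
rest is at most $C_\delta D$, by \eqref{end} and interior estimates for
the minimal graphs $w_i$. Young's inequality completes the proof.
\end{proof}

\begin{lemma}\label{cover}
For every $\delta>0$ there is $C_\delta$ such that
$U^-\le\delta E+C_\delta T$ for large $j$.
\end{lemma}

\begin{proof}
We estimate $\area\{\theta_1=0\}$; the other term is treated in the
same way. By a blow-up we mean a limit of rescalings of $V_j$, with
scales tending to zero and centers tending to $\Gamma$. By monotonicity
it is a stationary integral varifold in $\R^{n+1}$ whose density at
infinity is at most two.

Fix a metric for weak convergence of measures on the unit ball, and a
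small $\beta_0>0$. Call $B_s(p)$ \emph{good} if $\|V^1\|$, rescaled
from $B_s(p)$ to the unit ball, is within $\beta_0$ of the area measure
of $\{x_1=0\}$. Put $E(p,s)=s^{-n}\sum_i\int_{B_s(p)}t_i^2\,dV^i$.

\emph{Step 1.} If $\beta_1$ and $s_0$ are small, the following holds
for large $j$. Suppose that $s\le s_0$, $\dist(p,\Gamma)\le s_0$,
$B_s(p)$ is good and $E(p,s)\le\beta_1$. Then $B_{s/2}(p')$ is good for
some $p'\in B_{s/8}(p)$ with $\pi_1(p')=\pi_1(p)$.

Indeed, counterexamples would give a blow-up whose normal is $\pm e_1$
or $\pm e_2$ almost everywhere in $B_1$. Test fields in the $z$
directions show that it is invariant in $z$ there. The fields
$\varphi e_2$ show that the part with normal $\pm e_1$ is invariant in
$x_2$. This part, which is the limit of $V^1$, is thus a sum of
hyperplanes $x_1=\mathrm{const}$. As $\beta_0$ is small, exactly one of
them, counted with multiplicity, meets $B_{3/4}$, and it meets
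$B_{1/9}$. Centering on it gives a contradiction.

\emph{Step 2.} Let $\theta_1(q)=0$. Then $q\in\Tu_{\delta_j}$, so
$B_{s_0}(q)$ is good. Apply Step 1 repeatedly, and stop at the first
ball $B_s(p)$ with $E(p,s)>\beta_1$. If the process never stops,
$\|V^1\|$ has positive upper density at a point over $q$. Since $V^1$
is rectifiable and $\theta_1(q)=0$, this happens only for a null set of
$q$. For the other $q$ we obtain a stopping ball, and
$s^n\le E/\beta_1\to0$.

\emph{Step 3.} Given $\delta$, there is $\eta>0$ with the following
property for large $j$. If
\begin{equation}\label{max}
  \int_{\pi_1^{-1}(B_R(q))}b\,dV\le\eta R^n\quad\text{for all }R>0,
\end{equation}
then the stopping radius satisfies
$\area(\{\theta_1=0\}\cap B_{10s}(q))\le\delta s^n$.

If not, we blow up at the stopping balls with $\eta\to0$. The normal of
the limit lies in the $(x_1,x_2)$-plane, so the limit is
$Z\times\R^{n-1}$ for a stationary integral $1$-varifold $Z$ in $\R^2$.
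By \cite{AA}, $Z$ is a locally finite net of segments. Its density is
at most two, so every vertex is a crossing of two lines or a triple
junction with angles $120^\circ$.

A tangent cone of $Z$ at infinity has at most four rays, counted with
multiplicity. All balls before the stopping ball were good and had
$E(\cdot,\cdot)\le\beta_1$. Hence, for $\beta_0$ and $\beta_1$ small,
exactly two rays are close to the $x_2$-axis, one in each direction,
and any others are close to the $x_1$-axis.

Suppose that $Z$ has a triple junction. The edges of $Z$ parallel to
one of its three edges form a stationary subnet. By monotonicity the
subnet has at least three rays at infinity, and the angles between them
are multiples of $60^\circ$. But among any three rays of $Z$, two are
nearly perpendicular. So there is no triple junction. Thus $Z$ consists
of one line nearly parallel to the $x_2$-axis and at most one
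transversal line. By Allard's theorem the convergence is graphical off
their intersection. The graphs near the first line belong to $V^1$, and
their projections cover $B_{10}$ up to measure $o(1)$. This is a
contradiction.

\emph{Step 4.} By the maximal inequality, \eqref{max} fails on a set of
area at most $CT/\eta$. Among the balls $B_{2s}(q)\subset\Sigma_1$ of
the remaining points, choose a disjoint family whose fivefold
enlargements cover these points. The corresponding stopping balls are
disjoint, so $\sum s^n\le E/\beta_1$. Hence
$\area\{\theta_1=0\}\le CT/\eta+\delta E/\beta_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
Since $\A(V)\ge0$, \eqref{low} and Lemma \ref{cover} with $\delta=1/16$
give $E+U^++U^-\le C(\A(V)+T+D)$. Then Lemma \ref{up} gives
\begin{equation}\label{cac}
  E+U^++U^-\le CD.
\end{equation}
If $D=0$, then $V=V_0$. Suppose that $D>0$ along a subsequence.

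We first show that $D$ does not concentrate at $\Gamma$. Let
$\{i,k\}=\{1,2\}$ and let $\delta>0$ be small. Use the test field
$\alpha(x_i)\varphi(x_k)\partial_k$, where
\begin{itemize}
\item $\alpha(t)=t^2$ on $[-\delta,\delta]$, $\alpha$ is supported in
$[-2\delta,2\delta]$, and $|\alpha'(t)|\le C|t|$;
\item $\varphi(t)=t/\delta$ on $[-\delta,\delta]$, $\varphi$ is
supported in $(-\delta_0,\delta_0)$, $|\varphi|\le C$, and
$-C\le\varphi'\le C/\delta$.
\end{itemize}
Its divergence on $S$ is
\[
  \alpha\varphi'\,\nabla^Sx_k\cdot\partial_k
  +\alpha'\varphi\,\nabla^Sx_i\cdot\partial_k
  +\alpha\varphi\dv_S\partial_k.
\]
On $V^i$ we have $|x_i|\le\delta$,
$\nabla^Sx_k\cdot\partial_k=1+O(t_i^2)$ and
$\nabla^Sx_i\cdot\partial_k=O(t_i)$. So there the divergence is at
least $\delta^{-1}x_i^2\mathbf 1_{\Tu_\delta}-C(x_i^2+t_i^2)$. On $V^k$
the quantities $\nabla^Sx_k$, $\dv_S\partial_k$ and the projection of
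$\partial_k$ to $S$ are $O(|x_k|+t_k)$, and
$|\varphi|\le C|x_k|/\delta$. So there the divergence is
$O(x_k^2+t_k^2)$. Stationarity and \eqref{cac} give, with $C$
independent of $\delta$,
\[
  \int_{\Tu_\delta}x_i^2\,dV^i\le C\delta D.
\]

Hence a subsequence of $D^{-1/2}w_i$ converges smoothly on compact
subsets of $\Sigma_i\setminus\Gamma$ to functions $\bar w_i$ with
$\sum_i\int_{\Sigma_i'}\bar w_i^2=1$. The fields $\bar w_i\partial_i$
are $G$-invariant. They have finite Dirichlet integral on
$\Sigma_i\setminus\Gamma$, by \eqref{cac} and \eqref{end}.

It remains to show that they are Jacobi fields across $\Gamma$. Let $Y$
be a smooth field supported in $\Tu_{\delta_0}$. For $l=1,2$, let
$\ell_l(w;Y)$ be the term linear in $(w,\nabla w)$ in the expansion of
$\dv_SY$ on the graph $x_l=w$. For smooth $w$, and hence for $w$
locally in $H^1(\Sigma_l)$, the second variation formula gives
\begin{equation}\label{sec}
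  \int_{\Sigma_l}\ell_l(w;Y)=I_{\Sigma_l}(w\partial_l,Y^\perp).
\end{equation}
By the area formula and \eqref{cac},
$\int(\dv_{\Sigma_l}Y)\circ\pi_l\,dV^l=O(D)$. The difference
$\dv_SY-(\dv_{\Sigma_l}Y)\circ\pi_l$ is $O(|x_l|+t_l)$, so its integral
over $\Tu_\delta$ is $O(\sqrt{\delta D})$. Divide $\int\dv_SY\,dV=0$ by
$\sqrt D$, and let $j\to\infty$ and then $\delta\to0$. We get
\begin{equation}\label{lin}
  \sum_l\int_{\Sigma_l\setminus\Gamma}\ell_l(\bar w_l;Y)=0.
\end{equation}

Take $Y=x_k\chi(x_k/s)Y'$ with $Y'=\chi(x_i)\psi(z)\partial_i$, and let
$s\to0$. The coefficients of $\ell_i$ stay bounded and their support
shrinks to $\Gamma$, so the term $l=i$ tends to zero. On the other hand
$\ell_k(w;Y)=\dv_{\Sigma_k}(wY')$. Thus the jump of $\bar w_k$ across
$\Gamma$ is orthogonal to every $\psi$, and it vanishes. So both fields
$\bar w_l\partial_l$ belong to $\mathcal D$.

Finally take $Y=\chi(x_i)\psi(x_k,z)\partial_i$, which is tangent to
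$\Sigma_k$. Then \eqref{sec} and \eqref{lin} give
$I_{\Sigma_i}(\bar w_i\partial_i,\psi\partial_i)=0$. So
$\bar w_i\partial_i$ is a Jacobi field on all of $\Sigma_i$. By (H2),
$\bar w_1=\bar w_2=0$, a contradiction.
\end{proof}

\section{Variational framework}\label{var}

We work on closed manifolds $N_L$. In Case A, $N_L=M$. In Case B we
close up each end by replacing $\R^n$ with the torus $\R^n/4L\Z^n$,
using the metric
\[
  dx^2+\big(1+\beta(y)\sin^2(\pi x/h)\big)^{2/n}|dy|^2.
\]
Here $\beta$ is a fixed cutoff function of $|y|-L$, equal to $0$ on
$B_L$ and to $1$ outside $B_{L+1}$. We cut off $f_0$ to zero between
$|y|=L/2$ and $|y|=L$. This gives closed hypersurfaces $P_L,\Sigma_L$.
For a varifold or a phase on $N_L$, let $\A$ denote its mass or
perimeter minus $\area(P_L)+\area(\Sigma_L)$.

Let $\mathcal L_P$ be the flat line bundle obtained from the trivial
one by cutting along $P_L$ and regluing with the sign $-1$. It has a
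unit section $s_P$ that is parallel off $P_L$ and changes sign across
it. Define $\mathcal L_\Sigma$ and $s_\Sigma$ likewise, and put
\[
  \mathcal L=\mathcal L_P\otimes\mathcal L_\Sigma,\qquad
  u_0=s_Ps_\Sigma.
\]
The same definitions apply on $M$. Unless stated otherwise, phases are
sections of $\mathcal L$.

The group $\hat G$ generated by $G$ and $\tau$ acts on these bundles so
as to fix $s_P$ and $s_\Sigma$. Let $\sigma$ be the action of $\tau$.
In a local trivialization near $P$ it reads $\sigma u=-u\circ\tau$.
Hence
\begin{equation}\label{split}
  |\partial v|=|\partial s_P|+|\partial(s_Pv)|
  \quad\text{if }\sigma v=v.
\end{equation}

In an end, $\mathcal L$ is nontrivial on each circle
$y=\mathrm{const}$, so a phase jumps on almost every such circle. If
$|\partial v|\le\|V\|$, the mass of $V$ over any set of $y$'s is thus
at least the measure of that set. We call the difference the
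\emph{excess}. It dominates a multiple of
$\int(1-(\nu\cdot\partial_x)^2+\beta\sin^2(\pi x/h))\,dV$ over that
set.

For small $r>0$ put $d_r(v)=\|v-u_0\|_{L^1(M_{1/r})}$. Let $\Lambda$ be
a constant, to be fixed in the proof of Lemma \ref{white}. Consider
$G$-invariant integral varifolds $V_k$ and phases $v_k$ on $N_{L_k}$,
with $L_k\to\infty$, such that
\[
  |\partial v_k|\le\|V_k\|,\qquad d_r(v_k)\le\sqrt r,\qquad
  \limsup\A(V_k)\le0.
\]
Suppose that the mean curvature of $V_k$ is bounded by $\Lambda$ and
vanishes outside $M_{1/r}$. A local limit $(V,v)$ on $M$ of such a
sequence is called an \emph{$r$-limit}.

\begin{lemma}\label{rl}
As $r\to0$, the $r$-limits $V$ converge to $V_0$. If $R_1$ is large and
$r$ is small, they are admissible and $\A(V_k)\to\A(V)$. As $r\to0$,
their ends converge to those of $V_0$ uniformly in $C^1$. The same
holds with $P$ omitted throughout, the middle end being empty for
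$|y|>R_1$.
\end{lemma}

\begin{proof}
The excess is nonnegative, so for every large $R$
\[
  \limsup\|V_k\|(M_R)\le\|V_0\|(M_R)+\kappa(R).
\]
In particular subsequential limits exist. As $r\to0$ we have $v\to u_0$
in $L^1_{\rm loc}$, so any limit of $\|V\|$ is at least $\|V_0\|$.
Since $\kappa(R)\to0$, it equals $\|V_0\|$.

It follows that the excess of $V_k$ over $|y|>R$ is at most
$\kappa(R)+o(1)$, as $k\to\infty$ and then $r\to0$. Choose $R_1$ so
that $\kappa(R_1-1)$ is small in terms of $\Lambda$. Allard's theorem
then applies in balls of a fixed small radius. It shows that over
$|y|>R_1$ each end of $V_k$ is a single graph $x=f_k(y)$ with small
gradient and a uniform local $C^{1,\alpha}$ bound. If $P$ is omitted,
the middle end has small mass, so it is empty by monotonicity.

Where $\beta=1$, the function $f_k$ is small modulo $h$. Annuli in
$\R^n$ are simply connected, so $f_k$ has a real lift that is small
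there. Cut it off between $|y|=L_k+1$ and $|y|=L_k+2$. The Sobolev
inequality on the exterior of a ball then bounds
$\|f_k\|_{L^{2^*}}^2$ on $R<|y|<L_k+1$ by a constant times the excess
over $|y|>R$. With the gradient bound, this shows that $f_k$ is
uniformly small and that $V$ is admissible. Taking $R$ large gives the
uniform convergence of the ends.

For $R>1/r$, test the minimal surface equation with $\zeta^2f_k$, where
$\zeta=0$ on $B_R$ and $\zeta=1$ outside $B_{2R}$. Since $f_k$ is small,
this gives
\[
  \int_{|y|>2R}\big(|\nabla f_k|^2+\beta f_k^2\big)
  \le CR^{-2}\int_{R<|y|<2R}f_k^2
  \le C\|f_k\|^2_{L^{2^*}(R<|y|<2R)}.
\]
The left side controls the excess over $|y|>2R$. The right side tends
to zero as $k\to\infty$ and then $R\to\infty$. Hence
$\A(V_k)\to\A(V)$.
\end{proof}

Let $m$ be the index of $I_\Sigma$ on the $\hat G$-invariant fields in
$\mathcal D$. Choose smooth, compactly supported, $\hat G$-invariant
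fields $\phi_1,\dots,\phi_m$ with
$I_\Sigma(\phi_i,\phi_k)=-\delta_{ik}$. By (H2), $I_\Sigma$ is coercive
on the invariant fields that are $I_\Sigma$-orthogonal to them.

Identify normal fields with functions, let $\mathcal J$ be the Jacobi
operator, and trivialize $\mathcal L_\Sigma$ near $\Sigma$ so that
$s_\Sigma=\operatorname{sign}x_2$. Define a $\hat G$-invariant map
$Q=(Q_1,\dots,Q_m)$ by
\[
  Q_i(u)=\frac12\int(\mathcal J\phi_i)\circ\pi_2\;\chi(x_2)\,
  (s_\Sigma-s_Pu).
\]
Let $u_\phi$ be the phase obtained from $u_0$ by moving $\Sigma$ to the
normal graph of $\phi$. As $\|\phi\|_{C^1}\to0$,
\begin{equation}\label{tay}
\begin{aligned}
  \A(u_\phi)&=\tfrac12I_\Sigma(\phi,\phi)+o(\|\phi\|_{\mathcal D}^2),\\
  Q_i(u_\phi)&=-I_\Sigma(\phi_i,\phi)+o(\|\phi\|_{\mathcal D}).
\end{aligned}
\end{equation}
Consequently $\A(u_\phi)+|Q(u_\phi)|^2\ge0$ for $\hat G$-invariant
$\phi\in\mathcal D$ that are small in $C^1$.

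The next lemma is a version of White's theorem \cite{Wh,IM}. We prove it
by penalization, as in \cite{AFM,IM}.

\begin{lemma}\label{white}
Let $r$ be small. If $L_k\to\infty$ and $v_k$ are $\hat G$-invariant
phases on $N_{L_k}$ with $d_r(v_k)\le r$ and $Q(v_k)=0$, then
$\liminf\A(v_k)\ge0$.
\end{lemma}

\begin{proof}
Let $v$ be a $\hat G$-invariant phase, and let $\zeta$ be a cutoff
equal to $1$ on $M_{1/r-1}$ and $0$ outside $M_{1/r}$. Estimate
$\int\zeta\,d|\partial(s_Pv)|$ from below by the divergence theorem for
the field $\zeta\chi(x_2)\nabla x_2$. Estimate the rest of the
perimeter by the nonnegativity of the excess. With \eqref{split} we
obtain, for large $L$,
\[
  \A(v)\ge-C_0d_r(v)-C_0r,
\]
where $C_0$ is independent of $r$ and $R_1$. Set $\Lambda=4C_0+1$.

Suppose that the lemma fails for arbitrarily small $r$. Minimize
\[
  \A(v)+|Q(v)|^2+2C_0(d_r(v)-r)_+
\]
among $\hat G$-invariant phases on $N_{L_k}$. Along a subsequence the
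minima stay below a negative constant. The minimizers $v_k'$ therefore
satisfy $d_r(v_k')\le3r$.

Vary them by $\hat G$-invariant vector fields, and average a general
field over $\hat G$. This shows that the jump set of $s_Pv_k'$ has mean
curvature at most $4C_0+C|Q(v_k')|\le\Lambda$, vanishing outside
$M_{1/r}$. Apply Lemma \ref{rl} with $P$ omitted. By Allard's theorem
the limit is the graph of an invariant $\phi\in\mathcal D$ that is
small in $C^1$, and the limit phase is $u_\phi$. Then
$\A(u_\phi)+|Q(u_\phi)|^2<0$, a contradiction.
\end{proof}

From now on $r$ is small and fixed. By Proposition \ref{gap} and Lemma
\ref{rl} we may assume that
\begin{equation}\label{iso}
  \text{every stationary $r$-limit $V\ne V_0$ has $\A(V)<0$.}
\end{equation}
Let $\Hs$ be the Hilbert space of $G$-invariant $H^1$ sections of
$\mathcal L$ over $N_L$, and set
\[
  \En(u)=\mu_\varepsilon(u)(N_L)-\area(P_L)-\area(\Sigma_L).
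\]
This functional is $\sigma$-invariant and of class $C^2$. Its critical
points solve the Allen--Cahn equation. By coercivity and the Rellich
theorem, a sequence along which $\En$ is bounded and $\En'$ converges
has a convergent subsequence.

Phases with $\A(v)\le1$ have uniformly bounded perimeter in $M_{1/r}$,
so they form a precompact set in $L^2(M_{1/r})$. Hence there is a
finite dimensional $\sigma$-invariant space $F$ of smooth $G$-invariant
sections supported in $M_{1/r}$, independent of $L$, whose $L^2$
projection $\Phi$ satisfies
$\|(1-\Phi)(v-u_0)\|_{L^2(M_{1/r})}\le r$ for all such $G$-invariant
$v$. Put $\rho(u)=\|\Phi(u-u_0)\|_{L^2}$. For $G$-invariant phases,
\begin{equation}\label{rho}
  \A(v)\le1\ \text{ and }\ \rho(v)\le2r\quad\Longrightarrow\quad
  d_r(v)\le\tfrac52r^2\le r.
\end{equation}

\begin{lemma}\label{link}
\begin{enumerate}
\item[(a)] There is $\delta\in(0,1)$ such that, for large $L$ and
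$\varepsilon<\varepsilon(L)$, no $u\in\Hs$ satisfies
$r\le\rho(u)\le2r$, $|\En(u)|\le\delta$ and
$\En'(u)=\langle f,\cdot\rangle_{L^2}$ with $f\in F$,
$\|f\|_{L^2}\le\delta$.
\item[(b)] For each $\eta>0$ there are $k\in\mathbb N$ and a linear map
$\Psi$ into $\R^k$ with $\Psi\circ\sigma=-\Psi$ such that, for large
$L$ and $\varepsilon<\varepsilon(L)$, every $u\in\Hs$ with
$\rho(u)\le2r$, $Q(u)=0$ and $\Psi(u)=0$ has $\En(u)>-\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise there are $\delta_k\to0$ and $L_k\to\infty$ for which
such $u$ exist with arbitrarily small $\varepsilon$. They are uniformly
bounded by the maximum principle. Let $\varepsilon\to0$, using
Proposition \ref{ac} and \eqref{rho}, and then let $k\to\infty$. We
obtain a stationary $r$-limit $(V,v)$ with $\A(V)=0$ and
$\rho(v)\ge r$. By \eqref{iso}, $V=V_0$. So $v=\pm u_0$ on each of the
finitely many components of $M\setminus(P\cup\Sigma)$. Since $d_r(v)$
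is small, $v=u_0$. This contradicts $\rho(v)\ge r$.

(b) Take continuous compactly supported sections $\psi_i$ on $M$, with
$\sigma\psi_i=-\psi_i$, that are dense in $L^1$ among such sections.
Suppose that $\Psi(u)=(\int u\psi_i)_{i\le k}$ fails for every $k$.
Letting $\varepsilon\to0$, we find $G$-invariant phases $v_k$ on
$N_{L_k}$, with $L_k\to\infty$, such that
\[
  \A(v_k)\le-\eta,\quad d_r(v_k)\le r,\quad Q(v_k)=0,\quad
  \int v_k\psi_i=0\ \ (i\le k).
\]
A subsequence converges in $L^1_{\rm loc}$ to a $\hat G$-invariant
phase $v$. In Case A this contradicts Lemma \ref{white}.

In Case B, $s_Pv$ has finite perimeter in the middle end, by
\eqref{split}. By the coarea formula we can choose $R>1/r$ such that
its slice $|y|=R$ in that end has arbitrarily small perimeter. The
isoperimetric inequality for small perimeter is uniform in $R$ on these
slices. So we may assume that on this slice $v$ differs from one of
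$\pm u_0$ on a set of area less than $\eta/2$. We may also assume that
none of $v_k,v$ has perimeter on $|y|=R$, and that the traces of $v_k$
converge there to that of $v$.

Define $v_k'$ to be $v$ on $M_R$, and the chosen $\pm u_0$ in the rest
of the middle end. Of the two outer ends beyond $R$, keep $v_k$ in the
one where it has less perimeter, and use $\sigma v_k$ in the other.
Then $v_k'$ is $\hat G$-invariant, $d_r(v_k')\le r$ and $Q(v_k')=0$.
Lower semicontinuity on $M_R$ and nonnegativity of the excess in the
middle end give $\A(v_k')\le-\eta/2+o(1)$. This contradicts Lemma
\ref{white}.
\end{proof}

\begin{proposition}\label{mm}
There is $d\in\mathbb N$, depending on $r$ but not on $L$ or
$\varepsilon$, with the following property. For large $L$ and small
$\varepsilon$, the functional $\En$ has a critical point $u$ of Morse
index at most $d$ in $\Hs$, with $\rho(u)<r$ and $\En(u)\le o(1)$ as
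$\varepsilon\to0$.
\end{proposition}

\begin{proof}
Let $B\subset\R^m$ be a closed ball of small radius $a_0$. For $a\in B$
let $\phi^a=\sum a_i\phi_i$, let $\Sigma^a$ be the normal graph of
$\phi^a$ over $\Sigma_L$, and set
\[
  \xi_0(a)=u_{\phi^a}\,
  \tanh\frac{\dist(\cdot,P_L)}{\sqrt2\,\varepsilon}\,
  \tanh\frac{\dist(\cdot,\Sigma^a)}{\sqrt2\,\varepsilon}.
\]
This is a continuous family of $\sigma$-invariant elements of $\Hs$. As
$\varepsilon\to0$ we have $\xi_0(a)\to u_{\phi^a}$ in $L^2$ and
$\En(\xi_0(a))\to\A(u_{\phi^a})$, uniformly in $a$. By \eqref{tay},
$\A(u_{\phi^a})\le-|a|^2/4$.

Take $\delta$ from Lemma \ref{link}(a), and $\eta>0$ with
$4\eta\le\delta r$ and $8\eta<a_0^2$. For small $\varepsilon$ we have
$\rho(\xi_0)<r$ and $\En(\xi_0)<\eta$ on $B$, while
\[
  \En(\xi_0(a))<-2\eta,\qquad Q(\xi_0(a))\cdot a>0
  \qquad\text{for }a\in\partial B.
\]
Take $k$ and $\Psi$ from Lemma \ref{link}(b), and put
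$Y=B\times\mathbb S^k$ and $d=m+k$. Let $\Xi$ be the class of
continuous maps $\xi:Y\to\Hs$ such that $\xi(a,-b)=\sigma\xi(a,b)$,
$\xi=\xi_0$ on $\partial Y$, and
\begin{equation}\label{class}
  \rho(\xi)<2r,\qquad\En(\xi)+\delta(\rho(\xi)-r)_+<\eta.
\end{equation}
It contains $\xi_0$. By Lemmas \ref{bu} and \ref{link}(b),
\[
  -\eta\le c:=\inf_{\xi\in\Xi}\max_Y\En(\xi)\le\max_B\En(\xi_0)=o(1).
\]
Let $K$ be the compact set of critical points with $\En=c$ and
$\rho\le2r$. By Lemma \ref{link}(a), $\rho<r$ on $K$. Suppose that
every point of $K$ has index greater than $d$; this includes the case
$K=\emptyset$. We shall push a map of $\Xi$ below the level $c$,
adapting the argument of Lazer and Solimini \cite{LS}.

Regard $\En''(u)$ as a self-adjoint operator on $\Hs$. By compactness
there are $\omega,s>0$ such that, within distance $4s$ of $K$,
\begin{itemize}
\item $\rho<r$ and $-2\eta<\En<\eta$;
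\item $\En''<-4\omega$ on some subspace of dimension $d+1$;
\item $\En''$ varies by at most $2\omega$ on segments of length $s$.
\end{itemize}

\emph{Deformation away from $K$.} There is $\alpha\in(0,\eta)$ with the
following property. If $|\En(u)-c|\le\alpha$, $\rho(u)\le2r$ and
$\dist(u,K)\ge s/2$, then some unit vector $e$ satisfies
$\En'(u)e<-\alpha$. If in addition $\rho(u)\ge r$, we can require
\[
  \En'(u)e+\delta\|\Phi e\|_{L^2}<-\alpha.
\]
Indeed, in the latter case compactness and Lemma \ref{link}(a) keep
$\En'(u)$ at a positive distance from the compact convex set
$\{\langle f,\cdot\rangle_{L^2}:f\in F,\ \|f\|_{L^2}\le\delta\}$, and
we separate the two.

A partition of unity and symmetrization give a $\sigma$-equivariant
locally Lipschitz field of norm at most one, supported in
$\{\En\ge-2\eta\}$. Along its flow neither $\En$ nor
$\En+\delta(\rho-r)_+$ increases, and $\En$ decreases at rate at least
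$\alpha$ on the set just described. The flow preserves $\Xi$, because
at a moving point \eqref{class} gives
$\delta(\rho-r)_+<3\eta<\delta r$.

Fix $0<\alpha'<\min(\alpha,\alpha s/2,\omega s^2)$. In time $s/2$ the
flow takes every point with \eqref{class}, $\En\le c+\alpha'$ and
$\dist(\cdot,K)\ge s$ into $\{\En<c\}$.

\emph{Deformation near $K$.} Take $\xi\in\Xi$ with
$\max\En(\xi)<c+\alpha'/2$. On the compact set
$Y_1=\{\dist(\xi,K)\le3s\}$, let $\Pi=(-\En''(\xi)-4\omega)_+$. This is
a continuous equivariant family of nonnegative operators of rank
greater than $d$.

We claim that there is an arbitrarily small continuous equivariant map
$\zeta:Y_1\to\Hs$ with $\Pi(\nabla\En(\xi)+\zeta)\neq0$ everywhere.
Cover $Y_1$ by finitely many small compact sets, each disjoint from its
antipodal image, near each of which $\Pi$ is positive definite on a
fixed subspace $F'$ of dimension $d+1$. On such a set, any small change
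of the $F'$-component of $\Pi(\nabla\En(\xi)+\zeta)$ is produced by a
small $F'$-valued change of $\zeta$. Since $\dim Y=d$, we can make this
component nonzero. Extend the change equivariantly, and treat the sets
in turn with smaller and smaller changes. This proves the claim.

Let $e$ be the unit vector opposite to $\Pi(\nabla\En(\xi)+\zeta)$.
Then $\En'(\xi)e\le\|\zeta\|$ and
$\langle\En''(\xi)e,e\rangle\le-4\omega$. Hence
\[
  \En(\xi+te)\le\En(\xi)+t\|\zeta\|-\omega t^2,\qquad0\le t\le s.
\]
Take $s\|\zeta\|<\alpha'/2$ and $t=\min\{s,(3s-\dist(\xi,K))_+\}$. Then
$\xi'=\xi+te$ belongs to $\Xi$, and $\En(\xi')\le c+\alpha'$. Where
$\dist(\xi',K)<s$ we have $t=s$, so $\En(\xi')<c$. The flow now takes
$\xi'$ to a map in $\Xi$ with $\max\En<c$, which contradicts the
definition of $c$.
\end{proof}

\section{Passing to the limit}\label{lim}

\begin{proof}[Proof of Theorem \ref{main}]
Consider Cases A and B, and fix a small $r$. In Proposition \ref{mm}
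let $\varepsilon\to0$ and then $L\to\infty$. By Proposition \ref{ac}
and \eqref{rho} we obtain a stationary $r$-limit $V_r$. Along a
diagonal sequence, $\|V_r\|$ is the local limit of
$\mu_{\varepsilon_j}(u_j)$, where the solutions $u_j$ have index at
most $d$ among $G$-invariant variations.

By Lemma \ref{rl}, $V_r\to V_0$ as $r\to0$. So outside a thin tube
around $\Gamma$, it is a smooth graph of multiplicity one over
$P\cup\Sigma$.

Let $p$ lie in the tube. Its stabilizer in $G$ fixes the nearest point
of $\Gamma$, so by (H2) it preserves the sign of $x_1x_2$. Hence it
acts on sections near $p$ by composition, with no change of sign. If
$u_j$ is unstable in a small annulus centered at $p$, the first
Dirichlet eigenfunction is therefore invariant under the stabilizer.
The sum of its translates is a $G$-invariant negative direction. Thus
$u_j$ is stable in at least one of any $d+1$ disjoint small annuli
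centered at $p$.

It follows that there is $s>0$ such that, for every $s'\in(0,s)$, a
subsequence of $u_j$ is stable in
$B_s(p)\setminus\overline{B_{s'}(p)}$. Otherwise we could choose
successively $d+1$ disjoint annuli in which $u_j$ is unstable for all
large $j$. By Proposition \ref{ac}(c), the support $S_r$ of $V_r$ is
smooth and embedded near $p$.

The tube carries little mass, so by monotonicity every component of
$S_r$ meets the graphical region. Hence $V_r=|S_r|$. Since $S_r$ is
smooth, $V_r\ne V_0$, and \eqref{iso} gives $\A(V_r)<0$.

Suppose that the index of $S_r$ stayed bounded along a sequence
$r\to0$. The same argument with annuli, together with the compactness
theorem of \cite{SS} for stable hypersurfaces of bounded area, would
make $P\cup\Sigma$ smooth in a punctured ball around a point of
$\Gamma$. So the index tends to infinity.

Suppose that $P\cup\Sigma$ is connected, but that $S_r$ splits into two
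disjoint nonempty closed parts along a sequence $r\to0$. Their limits
are nonzero stationary integral varifolds with sum $V_0$. By the
constancy theorem and balancing along $\Gamma$, each is a union of
components of $P$ and of $\Sigma$. So near some point of $\Gamma$ one
part converges to $P$ and the other to $\Sigma$. By Allard's theorem
the convergence is in $C^1$, and the two parts intersect. This
contradiction completes the proof of (i).

For (ii), write points of $\mathbb S^{n+1}$ as
$(x_1,x_2,z)\in\R\times\R\times\R^n$, with $P=\{x_1=0\}$ and
$\Sigma=\{x_2=0\}$. Let $G$ be generated by the maps
\[
  (x_1,x_2,z)\mapsto(-x_1,-x_2,z),\qquad
  (x_1,x_2,z)\mapsto(x_1,-x_2,-z).
\]
The first acts as $-\mathrm{id}$ on the normal planes of $\Gamma$. The
two elements that reverse $z$ fix no point of $\Gamma$. The Jacobi
fields are spanned by $z_l\partial_1$, $x_2\partial_1$ on $P$, and by
$z_l\partial_2$, $x_1\partial_2$ on $\Sigma$. The first generator
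reverses those containing $z_l$, and the second reverses the other two.
So (H2) holds.

For a Clifford hypersurface, let $G$ consist of the sign changes of the
coordinates other than the one defining $P$. The Jacobi functions are
spanned by the coordinates on $P$, and by the products of one
coordinate from each factor on $\Sigma$. Each is odd under an element
of $G$, and $G$ preserves both unit normals. So (H2) holds again.

For (iii), use Case B. By Lemma \ref{rl}, for small $r$ the
hypersurface $S_r$ lies in the neighborhood of $P\cup\Sigma$ that $M$
shares with $\R^{n+1}$. It is thus a complete, connected, properly
embedded minimal hypersurface of $\R^{n+1}$. Its three ends are minimal
graphs of bounded slope asymptotic to $x=0$ and $x=\pm h$. Such graphs
decay like $|y|^{2-n}$ and have curvature $O(|y|^{-n})$, so the total
curvature is finite.

The symmetries of $S_r$ preserve the $x$-direction. They also fix the
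center of the smallest ball containing the points of maximal curvature,
and by $G$-invariance this center lies on the $x$-axis. Hence the
symmetry group is compact, and its Lie algebra is a $G$-invariant
subspace of $\mathfrak{so}(n)$. The signed permutations act irreducibly
on $\mathfrak{so}(n)$. So if the group were infinite, $S_r$ would be
rotationally symmetric, hence a hyperplane or a catenoid. Neither has
three ends.
\end{proof}

\end{document}
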